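\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\BL}{\mathbb{L}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\BQ}}
\newcommand{\gS}{\Sigma}
\newcommand{\gC}{\Gamma}
\newcommand{\gO}{\Omega}
\newcommand{\gep}{\varepsilon}
\newcommand{\hh}{\widehat{h}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Stab}{Stab}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Uniform independence and dimension]{Uniform independence in linear
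groups: the dependence on the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if a finite symmetric set of $d\times d$ matrices generates a
group which is not virtually solvable, then two words of length at most $d^{C}$
in positive characteristic, and at most $d^{Cd}$ in characteristic zero, freely
generate a free subgroup. Here $C$ is an absolute constant. The first bound is
optimal up to the value of $C$. We also bound Breuillard's height gap from
below by $d^{-Cd}$, and prove that the word length in characteristic zero is
polynomial in $d$ if and only if the inverse of the height gap is.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Two elements of a group are called \emph{independent} when they are free
generators of a free subgroup. By the Tits alternative \cite{Tits}, a finitely
generated linear group $\gC$ is virtually solvable or contains an independent
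pair. Breuillard and Gelander \cite{BG2}, sharpening the work of Eskin, Mozes
and Oh \cite{EMO} on free semigroups, found such a pair in a ball whose radius
depends on $\gC$ but not on the generating set. Breuillard \cite{Br1} then
proved that a radius $N(d)$ depending only on the size $d$ of the matrices
suffices, and observed that $N(d)$ must tend to infinity. These proofs do not
state how fast, and we know of no bound for $N(d)$ in the literature, in any
characteristic.

Throughout the paper $\gS$ is a finite symmetric set containing the identity,
and $C$ is an absolute constant which may change from line to line. Our main
result is the following.

\begin{thm}\label{thm1}
Let $K$ be a field and suppose that $\gS\subset\GL_d(K)$ generates a group
which is not virtually solvable. Then $\gS^m$ contains two independent
elements, where
\[
m\le d^{C}\quad\text{if }\operatorname{char}K>0,\qquad\qquad
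m\le d^{Cd}\quad\text{if }\operatorname{char}K=0 .
\]
\end{thm}

In every characteristic $m$ must be allowed to grow at least linearly with $d$
(Proposition \ref{prop:lower}). So in positive characteristic the correct order
is a power of $d$. One would like a polynomial bound in characteristic zero as
well. We do not prove this, but the next two theorems locate the remaining
difficulty.

Theorem \ref{thm1} reduces to a statement about the classical groups $\SL_n$,
$\Sp_n$ and $\SO_n$. In it $\hh$ is the normalized height of \cite{Br2}. The
definition and our conventions on classical groups are given in Section
\ref{sec:prelim}.

\begin{thm}\label{thm2}
Let $\BG\le\SL_n$ be a classical group over an algebraically closed field
$\gO$, suppose that $\gS\subset\BG(\gO)$ generates a Zariski dense subgroup
$\gC$, and let $L\ge1$ be an integer. Then $\gS^m$ contains two independent
elements, where
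\begin{enumerate}
\item $m\le n^C$ if some element of $\gC$ has a trace which is transcendental
over the prime field, as always happens in positive characteristic;
\item $m\le n^CL$ if $\gS\subset\BG(\Qb)$ and $\hh(\gS)\ge 1/L$;
\item $m\le n^CL$ if $|\gS^L|\ge\exp(n^9)$;
\item $m\le n^{Cn}$ in all cases.
\end{enumerate}
\end{thm}

Let $\gep(d)$ be the infimum of $\hh(\gS)$ over all $\gS\subset\GL_d(\Qb)$
which generate a group that is not virtually solvable. Breuillard's height gap
theorem \cite{Br2} says that $\gep(d)>0$. Its proof is effective, but no bound
is recorded (see the introduction of \cite{BB}). The shorter proof of Chen,
Hurtado and Lee \cite{CHL} depends on the length of an almost law for the
unitary group, for which they quote a doubly exponential estimate. Breuillard
has asked whether $1/\gep(d)$ is bounded by a polynomial \cite[Section 3]{CHL}.
Write $N_0(d)$ for the least $m$ that works in Theorem \ref{thm1} for all
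fields of characteristic zero.

\begin{thm}\label{thm3}
For all $d\ge2$ we have $\gep(d)\ge d^{-Cd}$. Moreover
\[
N_0(d)\le d^C/\gep(2d)\qquad\text{and}\qquad 1/\gep(d)\le d^C N_0(2d).
\]
In particular $N_0(d)$ is polynomially bounded if and only if Breuillard's
question has a positive answer.
\end{thm}

As in \cite{Tits,BG2,Br1}, the independent pair comes from ping-pong in an
exterior power over a well chosen valued field. The dimension of that exterior
power can be exponential in $n$, so we may only use estimates in which it
enters through its logarithm. We quote the theorems of \cite{Br1,Br2} for groups
of bounded rank, and work with classical groups of large rank. The reduction is
in Section \ref{sec:reduction}.

Section \ref{sec:place} contains the main tool, Proposition \ref{prop:place}.
Suppose that no nonzero polynomial function on $\BG$ of degree at most $t$
vanishes on $\gS^m$. We show that at some place, where $\gS$ has large
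displacement, no polynomial of somewhat lower degree is even \emph{small} on
$\gS^m$. The idea of selecting the place by comparing heights is taken from
\cite{Br1}. Here we apply it to a single interpolation determinant, in the
manner of Laurent \cite{Lau}.

To use this tool we must get out of hypersurfaces of degree polynomial in $n$
in polynomially many steps. The escape lemma of \cite{EMO}, and its linearized
form in \cite{BB}, cost at least exponentially many steps, and the constant in
the logarithmic bound of \cite{BB} depends on $n$ in an unspecified way. In
Section \ref{sec:escape} we first use Proposition \ref{prop:place} in degree
two, where escape is cheap, to get exponential growth. We then deduce escape in
high degree from growth, by an argument modelled on the zero estimates of Masser
and W\"ustholz \cite{MW}.

Section \ref{sec:pingpong} constructs the ping-pong players. It follows the
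method of \cite{BG1}, which uses the Cartan decomposition and separating sets
in the sense of \cite{AMS}. Explicit criteria of this type for a given pair of
matrices are worked out in \cite{BEHHO}.

In Section \ref{sec:gap} we prove the height gap for classical groups by a new
argument, which uses neither equidistribution nor almost laws. It compares the
size of the determinant $\det(\tr(y_iy_j)^t)$ with its divisibility by
multinomial coefficients. It is close in spirit to the lower bounds for heights
of projective varieties in \cite{BGS}. The three theorems are assembled in
Section \ref{sec:proofs}, and Section \ref{sec:appl} gives applications and the
linear lower bound.

\section{Some preliminaries}\label{sec:prelim}

\subsection{Classical groups over valued fields}
A \emph{classical group} $\BG$ is one of the split groups $\SL_n$, $\Sp_n$,
$\SO_n$ with $n\ge5$, viewed as a smooth closed subgroup scheme of $\SL_n$ over
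$\BZ$ with connected fibres. The quadratic form is $\sum x_ix_{-i}$ or
$x_0^2+\sum x_ix_{-i}$. We never consider $\SO_n$ with $n$ odd over a field of
characteristic $2$, although $2$ may be a residue characteristic. Thus $\BG$
acts irreducibly on $n$-space, its centre has at most $n$ elements, and
$\dim\BG\ge n^2/3$. The diagonal matrices in $\BG$ form a maximal torus $T$.
The basis vectors $e_i$ have distinct weights, and $T$ has at most $n$
coordinates, in which every weight has exponents in $\{0,\pm1\}$.

A \emph{valued field} $k$ is either $\BC$, in which case we put $\kappa=1$, or
the algebraic closure of a complete discretely valued field, in which case we
put $\kappa=0$. We give $k^n$ the standard Hermitian norm or the sup norm. The
one exception is $\SO_n(\BC)$ with $n$ odd, where we let $e_0$ have length
$\sqrt2$, so that the group is self-adjoint. Let $U$ be the group of isometries
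in $\BG(k)$. It is a connected maximal compact subgroup if $k=\BC$, and the
group of integral points otherwise. Matrix entries on $U$ have absolute value
at most $2^\kappa$. We write $\|g\|$ for the operator norm and
$\|\gS\|=\max_{g\in\gS}\|g\|$.

We use the following standard facts; see \cite{BT} for the non-Archimedean
case. The group $U$ is Zariski dense and contains representatives of the Weyl
group. We have
\[
\BG(k)=UT(k)U\qquad\text{and}\qquad \BG(k)=UP(k)
\]
for every Borel subgroup $P\supset T$. The space $\BG(k)/U$, with base point
$o$, carries an invariant metric such that
$d(o,ao)^2=\sum_i(\log|a_i|)^2$ for $a\in T(k)$ with diagonal entries $a_i$.
It is a symmetric space or a subset of a Euclidean building. Any two points
$y,y'$ have a midpoint $y''$, because $T(k)$ is divisible, and for all $z$
\begin{equation}\label{eq:CN}
d(z,y'')^2\le\tfrac12d(z,y)^2+\tfrac12d(z,y')^2-\tfrac14d(y,y')^2 .
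\end{equation}

\subsection{Norms of polynomials}
Let $R_t$ be the space of functions on $\BG$ given by polynomials of degree at
most $t$ in the matrix entries. It is stable under left and right translation,
and its dimension $\rho_t$ satisfies
\begin{equation}\label{eq:rho}
\rho_t\le\min\{(t+1)^{n^2},\,(n^2+1)^t\}.
\end{equation}
Over a valued field put $\|f\|=\sup_U|f|$.

\begin{lem}\label{lem:poly}
\begin{enumerate}
\item If $f\in R_t$ and $g\in\BG(k)$, then
$|f(g)|\le(2t+1)^{\kappa n}\|g\|^t\|f\|$.
\item If $f\in R_s$ and $f'\in R_t$, then
$\|ff'\|\ge4^{-\kappa n(s+t)}\|f\|\,\|f'\|$.
\item Every subspace $I\subset R_t$ is the image of a projection of $R_t$ of
norm at most $\rho_t^{\kappa}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $g=uau'$. On $T$, the function $x\mapsto f(uxu')$ is a combination of
at most $(2t+1)^n$ characters, each a product of at most $t$ weights. Each
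coefficient is bounded by the supremum on $T\cap U$, hence by $\|f\|$.

(2) If $\kappa=0$, a scalar multiple of a nonzero $f$ is integral with nonzero
reduction. The special fibre is geometrically integral and $U$ maps onto its
points. Hence $\|f\|$ is attained and the norm is multiplicative. If $k=\BC$,
choose $u,u'\in U$ at which $|f|$ and $|f'|$ are maximal, and restrict both
functions to $uT'$, where $T'$ is a maximal torus of $U$ containing $u^{-1}u'$.
We get Laurent polynomials in at most $n$ variables with exponents in $[-s,s]$
and $[-t,t]$. Their suprema are at most $4^{ns}$ and $4^{nt}$ times their
Mahler measures \cite{Mah}. The Mahler measure is multiplicative and does not
exceed the supremum.

(3) Take a basis $(p_i)$ of $I$ and points $u_j\in U$ maximizing
$|\det(p_i(u_j))|$. The maximum exists by compactness, or by the argument in
(2), and is not zero. By Cramer's rule the functions $L_j\in I$ with
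$L_j(u_i)=\delta_{ij}$ have norm $1$. Use $f\mapsto\sum_jf(u_j)L_j$.
\end{proof}

\subsection{Displacement and heights}
For $\gS\subset\BG(k)$ put
\[
\ell(\gS)=\inf_{c\in\BG(k)}\log\|c\gS c^{-1}\|\ge0 .
\]
The next lemma is essentially \cite[Proposition 2.9]{Br2}; see also \cite{BF}.

\begin{lem}\label{lem:sqrt}
For all $j\ge1$ we have $\ell(\gS^j)\ge\frac12\sqrt{j/n}\;\ell(\gS)$.
\end{lem}

\begin{proof}
Note that $\log\|g\|\le d(o,go)\le\sqrt n\log\max\{\|g\|,\|g^{-1}\|\}$. In
particular every point is moved at least $\ell(\gS)$ by some element of $\gS$.
Let $r_j$ be the infimum of the radii of balls containing $\gS^jo$. Suppose
$\gS^{j+1}o$ lies in a ball of radius $r$ about $y$, and choose $\sigma\in\gS$
with $d(y,\sigma y)\ge\ell(\gS)$. Then $\gS^jo$ is within $r$ of both $y$ and
$\sigma y$, so \eqref{eq:CN} gives $r_j^2\le r^2-\ell(\gS)^2/4$. Hence
$j\,\ell(\gS)^2/4\le r_j^2\le n(\log\|\gS^j\|)^2$. Apply this to every
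conjugate of $\gS$.
\end{proof}

Let $\BK$ be a number field, or a function field in one variable over an
arbitrary field of constants. Its places $v$ carry weights $n_v>0$ with
$\sum_vn_v\log|x|_v=0$ for $x\in\BK^*$. For a number field we let $|\cdot|_v$
extend a standard absolute value of $\BQ$, and take $\sum_{v\mid p}n_v=1$ for
each $p\le\infty$. Let $k_v$ be the algebraic closure of the completion at $v$,
and let $\ell_v$ be the function $\ell$ over $k_v$. For $\gS\subset\BG(\BK)$ put
\[
h_\BG(\gS)=\sum_vn_v\ell_v(\gS).
\]
We write $h_{\SL}(\gS)$ for the same quantity when $\gS$ is regarded as a
subset of $\SL_n$. The normalized height of a set of matrices $\gS$ over a
number field is
\[
\hh(\gS)=\sum_vn_v\log r_v(\gS),\qquad
r_v(\gS)=\lim_{j\to\infty}\|\gS^j\|_v^{1/j}.
\]
It satisfies $\hh(\gS^j)=j\,\hh(\gS)$, and for $\gS\subset\BG(\BK)$
\begin{equation}\label{eq:heights}
\hh(\gS)\le h_{\SL}(\gS)\le h_\BG(\gS),\qquad
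h_{\SL}(\gS)\le\hh(\gS)+\tfrac12\log n .
\end{equation}
The first two inequalities are clear. For the last, at a finite place
$r_v(\gS)$ equals the infimum of the norms of the conjugates of $\gS$
\cite[Lemma 2.1]{Br2}. At an infinite place it is the infimum of $\|\gS\|$ over
all norms on $\BC^n$, and by John's theorem every norm is within a factor
$\sqrt n$ of a Hermitian one.

\subsection{Density in bounded degree}
Call a subset of $\BG$ \emph{$t$-dense} if no nonzero element of $R_t$ vanishes
on it. This property is unaffected by extension of the field. The following
linear form of the escape lemma is well known; compare \cite{BB}.

\begin{lem}\label{lem:trivial}
If $\gS$ generates a Zariski dense subgroup of $\BG$, then $\gS^{\rho_t}$ is
$t$-dense.
\end{lem}

\begin{proof}
The spaces $I_j=\{f\in R_t:f|_{\gS^j}=0\}$ decrease, and $f\in I_{j+1}$ if and
only if $f(\sigma\,\cdot)\in I_j$ for all $\sigma\in\gS$. So once two
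consecutive terms agree the sequence is constant, and by density it is then
zero.
\end{proof}

The degree of a closed subset of affine space will mean the sum of the degrees
of its irreducible components. We need two forms of B\'ezout's theorem
\cite{He,HS}. The intersection of a closed set $X$ with any family of
hypersurfaces of degree at most $D$ has degree at most $D^{\dim X}\deg X$. An
irreducible closed set $W$ is the zero set of a family of polynomials of degree
at most $\deg W$. Since $\BG$ is a component of a set defined by equations of
degree at most $n$ in $n^2$ variables, the first statement gives:
\begin{equation}\label{eq:bezout}
\begin{gathered}
\text{a subset of $\BG$ defined by equations of degree at most $D$}\\
\text{has degree at most $(nD)^{n^2}$.}
\end{gathered}
\end{equation}

\section{Reduction to the classical groups}\label{sec:reduction}

We pass to one simple factor rather than to the identity component of the
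Zariski closure. The latter may have index of order $d!$, or larger.

\begin{lem}\label{lem:simple}
Let $\gO$ be algebraically closed and suppose that $\gS\subset\GL_d(\gO)$
generates a group $\gC$ which is not virtually solvable. There are a subgroup
$\gC_1\le\gC$ generated by $\gS_1=\gC_1\cap\gS^{12d}$, a simple adjoint group
$\BH$ of rank less than $d$, and a homomorphism $\pi:\gC_1\to\BH(\gO)$ with
Zariski dense image. In characteristic zero, $\Ad\circ\pi$ is a subquotient of
the action of $\gC_1$ on $M_d(\gO)$ by conjugation.
\end{lem}

\begin{proof}
Let $\BL$ be the identity component of the Zariski closure of $\gC$. The
quotient of $\BL$ by its solvable radical is nontrivial and has rank less than
$d$. The group $\gC$ permutes its almost simple factors. Fix one of them, let
$\BH$ be its adjoint group, and let $\gC_1$ consist of the elements of $\gC$
that preserve this factor and induce an inner automorphism on it. A simple group
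has at most $6$ outer automorphism classes, so $[\gC:\gC_1]\le6d$. By
Schreier's lemma $\gS_1$ generates $\gC_1$. The action defines $\pi$, and the
image of $\gC\cap\BL$ is already dense. The last assertion follows by passing
to Lie algebras.
\end{proof}

\begin{lem}\label{lem:field}
Let $\BG$ be classical and suppose that $\gS\subset\BG(\gO)$ generates a
Zariski dense subgroup $\gC$.
\begin{enumerate}
\item If some element of $\gC$ has a trace which is transcendental over the
prime field, then $\gS\subset\BG(\BK)$ for a function field $\BK$ with
$h_\BG(\gS)>0$.
\item Otherwise $\gO$ has characteristic zero, and $\gS$ is conjugate in
$\GL_n(\gO)$ to a subset of $\BG(\Qb)$ which generates a Zariski dense subgroup.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\BK$ be generated by the matrix entries of $\gS$, and let
$\tau=\tr\gamma$ be transcendental. Extending $\tau$ to a transcendence basis,
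we view $\BK$ as a finite extension of $K_1(\tau)$ for a field of constants
$K_1$. At a pole $v$ of $\tau$ the element $\gamma$ has an eigenvalue of
absolute value greater than $1$. Hence $\ell_v(\gS)>0$.

(2) Let $\gO_0\subset\gO$ be the algebraic closure of the prime field. The
$\gO_0$-algebra generated by the entries of $\gS$ has a homomorphism onto
$\gO_0$. This gives a representation $\gamma\mapsto\gamma'\in\BG(\gO_0)$ of
$\gC$ with $\tr\gamma'=\tr\gamma$. By Burnside's theorem the matrix
$(\tr\gamma_1\gamma_2)_{\gamma_1,\gamma_2\in\gC}$ has rank $n^2$. So the
$\gamma'$ span $M_n(\gO)$ and satisfy the same linear relations as the
$\gamma$. Therefore $\gamma\mapsto\gamma'$ extends to an automorphism of
$M_n(\gO)$, which is inner. The image of $\gC$ is Zariski dense in $\BG$ for
reasons of dimension. In positive characteristic it would also be finite, which
is absurd.
\end{proof}

In Sections \ref{sec:place} to \ref{sec:gap}, $\BG\le\SL_n$ is a classical
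group and $n$ exceeds a sufficiently large absolute constant $n_0\ge8$. We shall
often assume the following.
\begin{itemize}
\item[(H)] The set $\gS\subset\BG(\BK)$ generates a Zariski dense subgroup
$\gC$. If $\BK$ is a function field then $h_\BG(\gS)>0$, and if $\BK$ is a
number field then $h_\BG(\gS)\ge1$.
\end{itemize}

\section{Choosing a place}\label{sec:place}

The following is an inequality of Remez type for a ball of the word metric.

\begin{prop}\label{prop:place}
Assume \textup{(H)}. Let $1\le\delta\le t$, put
$\theta=\rho_{t-\delta}/\rho_t$, and suppose that $\gS^m$ is $t$-dense. There
are a valued field $k\supset\BK$, a number $Q\ge2$ and a set $Y\subset\gS^m$
with $|Y|=\rho_t$ such that, after conjugating $\gS$ and $Y$ by an element of
$\BG(k)$,
\begin{enumerate}
\item $\|\gS\|\le Q$, and $\|\gS^j\|\ge Q^{\sqrt{j/n}/12}$ for all $j\ge1$;
\item $\max_{y\in Y}|f(y)|\ge Q^{-B}\|f\|$ for all $f\in R_\delta$ with
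coefficients in $k$, where $B=Ct(m+n^2)/\theta$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\rho=\rho_t$, $h=h_\BG(\gS)$ and $\ell_v=\ell_v(\gS)$. Choose monomials
$f_1,\dots,f_\rho$ forming a basis of $R_t$, and
$Y=\{y_1,\dots,y_\rho\}\subset\gS^m$ with
\[
\Delta=\det\big(f_i(y_j)\big)\ne0 .
\]
The group $\BG$ has no nontrivial characters, so it acts on $R_t$ by
conjugation with determinant $1$. Hence $\Delta$ does not change when $Y$ is
conjugated by an element of $\BG(k_v)$. This lets us use a different conjugate
at each place.

Put $\gep_v=1$ at the Archimedean places, and $\gep_v=0$ at the other places
where $\gS$ is integral. At the finitely many remaining places choose $\gep_v>0$
so small that $\sum_vn_v\gep_v\le2h$. This is possible by (H). At each place fix
a conjugate of $\gS$ with
\[
\log\|\gS\|_v\le q_v:=\ell_v+\gep_v,
\]
and, for this conjugate, define $\beta_v$ by
\[
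\exp(-\beta_v)=\inf_{0\ne f\in R_\delta}\ \frac{\max_Y|f|_v}{\|f\|_v}.
\]
Taking $f=1$ shows that $\beta_v\ge0$. We claim that
\begin{equation}\label{eq:local}
\rho^{-1}\log|\Delta|_v\le Aq_v-\theta\beta_v,\qquad A=Ct(m+n^2).
\end{equation}

Fix $v$ and a nonzero $f\in R_\delta$ with $\eta:=\max_Y|f|/\|f\|\le1$. Put
$\Lambda=(2t+1)^{\kappa n}4^{\kappa nt}\exp(tmq_v)$. By Lemma
\ref{lem:poly}(1), $\max_Y|p|\le\Lambda\|p\|$ for all $p\in R_t$. The subspace
$I=fR_{t-\delta}$ has dimension $\theta\rho$. Parts (1) and (2) of the same
lemma give the better bound $\max_Y|p|\le\eta\Lambda\|p\|$ for $p\in I$.

Using the projection of Lemma \ref{lem:poly}(3), write $f_i=f_i'+f_i''$. Here
$f_i'\in I$, the $f_i''$ lie in a fixed complement of $I$, and both have norm at
most $(2^{t+1}\rho)^\kappa$. Expand $\Delta$ by multilinearity in its rows into
$2^\rho$ determinants. Those with fewer than $\theta\rho$ rows from $I$ vanish,
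because their other rows are linearly dependent. Therefore
\[
|\Delta|_v\le(2^\rho\rho!)^\kappa\,
\big((2^{t+1}\rho)^\kappa\Lambda\big)^\rho\,\eta^{\theta\rho}.
\]
Now $\log\rho\le n^2t$ by \eqref{eq:rho}, and $\kappa\le q_v$. Taking the
infimum over $f$ proves \eqref{eq:local}.

By the product formula, \eqref{eq:local} yields
$\theta\sum n_v\beta_v\le A\sum n_vq_v\le3Ah$. Hence
\[
\sum_vn_v\big(\theta\beta_v/A+\gep_v\big)\le5h=5\sum_vn_v\ell_v .
\]
So there is a place with $\ell_v>0$ and $\theta\beta_v/A+\gep_v\le5\ell_v$.
Take $k=k_v$ and $Q=\exp(q_v)$. Then (2) holds because
$\beta_v\le5Aq_v/\theta$, and (1) follows from Lemma \ref{lem:sqrt} because
$q_v\le6\ell_v$. If $v$ is Archimedean then $Q\ge2$ already. Otherwise we
replace $|\cdot|_v$ by a large power of itself, which affects neither (1) nor
(2).
\end{proof}

Since $Q\ge2$, we can from now on use the estimates of Lemma \ref{lem:poly} with
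$\kappa=1$ whatever the field, and absorb the constants into powers of $Q$.

\section{Growth and escape from subvarieties}\label{sec:escape}

\subsection{Growth from degree two}

\begin{prop}\label{prop:growth}
Assume \textup{(H)}. There is $L\le n^C$ such that $|\gS^LF|\ge2|F|$ for every
finite set $F\subset\gC$. In particular $|\gS^{jL}|\ge2^j$ for all $j$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:trivial} we may apply Proposition \ref{prop:place} with
$\delta=t=2$ and $m=\rho_2$. Then $m$, $|Y|$ and $B$ are at most $n^C$. Put
$B_1=B+2m+8n$. By part (1) of that proposition there are $j\le n^C$ and
$w\in\gS^j$ with $\|w\|>nQ^{B+2B_1}$.

Write $w=uau'$. The function $x\mapsto\tr(wx)$ has norm at least $\|w\|$,
because a translate of its restriction to $u'^{-1}Tu^{-1}$ is $\tr(ax)$, whose
coefficients are the entries of $a$. So for some $y\in Y$ the element $g=wy$ has
$|\tr g|>nQ^{2B_1}$. Since $\det g=1$, it has eigenvalues $\lambda,\lambda'$
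with $|\lambda/\lambda'|>Q^{2B_1}$.

Choose nonzero linear forms with $\phi\circ g=\lambda\phi$ and
$\phi'\circ g=\lambda'\phi'$, and let $e$ be a highest weight vector for a Borel
subgroup $P\supset T$. The functions $f(x)=\phi(xe)$ and $f'(x)=\phi'(xe)$ are
nonzero by irreducibility. Scale them to have norm $1$, and put
\[
S=\{\gamma\in\gC:\ f'(\gamma)\ne0,\quad
Q^{-B_1}\le|f(\gamma)/f'(\gamma)|\le Q^{B_1}\}.
\]
Left multiplication by $g$ multiplies $f/f'$ by $\lambda/\lambda'$. So the sets
$g^iS$ are pairwise disjoint.

On the other hand, for each $\gamma\in\gC$ there is $y\in Y$ with
$y\gamma\in S$. Indeed, write $\gamma=u_0b$ with $u_0\in U$ and $b\in P(k)$.
The element $b$ scales $f$ and $f'$ by the same factor, so we may replace
$\gamma$ by $u_0$ in the ratio. The function $x\mapsto f(xu_0)f'(xu_0)$ lies in
$R_2$ and has norm at least $16^{-n}$. Hence
$|f(yu_0)f'(yu_0)|\ge16^{-n}Q^{-B}$ for some $y\in Y$. Each factor is at most
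$3^nQ^m$, so their ratio and its inverse are at most
$144^nQ^{B+2m}\le Q^{B_1}$.

Given $F$, there is therefore $y\in Y$ with $|yF\cap S|\ge|F|/|Y|$. The sets
$g^i(yF\cap S)$ for $0\le i<2|Y|$ are disjoint and lie in $\gS^LF$, where
$L=2|Y|(j+m)+m$.
\end{proof}

\subsection{Escape from growth}
The next statement holds over any field and makes no assumption on heights.

\begin{prop}\label{prop:escape}
Suppose that $\gS$ generates a Zariski dense subgroup of $\BG$ and that
$|\gS^L|\ge\exp(n^9)$. Then $\gS^m$ is $n^5$-dense for $m=n^2(L+n^7)$.
\end{prop}

\begin{proof}
We work over an algebraically closed field. Put $l=L+n^7$, and suppose that a
nonzero $f\in R_{n^5}$ vanishes on $\gS^m$. For $0\le j\le m$ let
\[
X_j=\{x\in\BG:f(\sigma x)=0\text{ for all }\sigma\in\gS^j\}.
\]
These are decreasing proper closed subsets containing $1$, and
$\gS^lX_{j+l}\subset X_j$. By \eqref{eq:bezout} their degrees are at most
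$D=n^{6n^2}$. Since $\dim\BG<n^2$, there is $j\le m-l$ with
$\dim X_j=\dim X_{j+l}$. Let $W$ be a component of $X_{j+l}$ of maximal
dimension. For $\sigma\in\gS^l$ the translate $\sigma W$ is a component of
$X_j$. Thus there are at most $D$ such translates.

Each translate of $W$ is defined by equations of degree at most $D$, and hence
so is its stabilizer in $\BG$. By \eqref{eq:bezout}, any intersection of such
stabilizers has at most $n^{7n^4}$ components. Along a strictly decreasing chain
of closed subgroups, each step lowers the dimension or at least halves the
number of components. So a strictly decreasing chain of such intersections has
at most $p$ terms, where
\[
p=\lfloor 8n^6\log_2n\rfloor\le n^7 .
\]

Put $H_i=\bigcap_{\sigma\in\gS^i}\Stab(\sigma W)$, so that
$H_{i+1}=\bigcap_{\sigma\in\gS}\sigma H_i\sigma^{-1}$. For some $i\le p$ we have
$H_{i+1}=H_i$. Then $H_i$ is normalized by $\gS$, hence by $\BG$. It is a proper
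subgroup since $W\ne\BG$, so it is central and $|H_i|\le n$. By the bound on
chains, $H_i$ is already the intersection of the stabilizers of
$\sigma_1W,\dots,\sigma_pW$ for suitable $\sigma_1,\dots,\sigma_p\in\gS^p$.

The map $\gamma\mapsto(\gamma\sigma_1W,\dots,\gamma\sigma_pW)$ on $\gS^L$ takes
at most $D^p$ values, and its fibres have at most $n$ elements. Hence
\[
|\gS^L|\le nD^p\le\exp(Cn^8\log^2n)<\exp(n^9),
\]
a contradiction.
\end{proof}

\section{Construction of the ping-pong players}\label{sec:pingpong}

\begin{prop}\label{prop:pingpong}
Assume \textup{(H)}. Then $\gS^{j}$ contains two independent elements for some
$j\le n^C$.
\end{prop}

Put $\delta=16n$. By \eqref{eq:rho} we have $\rho_{n^3\delta}<2^{n^3}$, so there
is a multiple $t\le n^3\delta\le n^5$ of $\delta$ with
$\rho_{t-\delta}\ge\rho_t/2$. By Propositions \ref{prop:growth} and
\ref{prop:escape}, $\gS^m$ is $t$-dense for some $m\le n^C$. Apply Proposition
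\ref{prop:place} with these values. Then $B\le n^C$. Put
\[
M=4^{256n^2}Q^{B+15mn},
\]
so that $2\le M\le Q^{n^C}$. The proof has four steps.

\subsection{Step 1: a contracting element}
By Proposition \ref{prop:place}(1) there are $j_0\le n^C$ and $w\in\gS^{j_0}$
with $\|w\|\ge M^{20n}$. Write $w=uau'$. As $\det a=1$, there is a nonempty
proper set of indices $I$ with
\[
\min_{i\in I}|a_i|\ge M^{20}\max_{i\notin I}|a_i| .
\]
Either the minimum is at least $M^{10}$ or the maximum is at most $M^{-10}$. In
both cases $\lambda=\prod_{i\in I}a_i$ satisfies $|\lambda|\ge M^{10}$.

Let $E=\bigwedge^{|I|}k^n$ with its natural norm. Let $e_I\in E$ be a unit vector
on the line of $\bigwedge_{i\in I}e_i$, and let $e_I^*$ be the corresponding
coordinate form. With $\xi=ue_I$ and $\phi=e_I^*\circ u'$ we have
\begin{equation}\label{eq:w}
\|\lambda^{-1}w\eta-\phi(\eta)\xi\|\le M^{-20}\|\eta\|\qquad(\eta\in E).
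\end{equation}

Choose a Borel subgroup containing $T$ all of whose roots satisfy
$|\alpha(a)|\ge1$. It fixes the line of $e_I$, and the opposite Borel subgroup
fixes the line of $e_I^*$. By the Iwasawa decomposition the cones
\[
\cX=k^*\cdot Ue_I\subset E,\qquad \cX^*=k^*\cdot(e_I^*\circ U)\subset E^*
\]
are therefore stable under $\BG(k)$.

\begin{lem}\label{lem:sep}
Every $y\in Y$ satisfies $\|y^{\pm1}\|_E\le M$. Given $\phi_i\in\cX^*$,
$\xi_i\in\cX$ and signs $s_i=\pm1$ for $1\le i\le16$, there is $y\in Y$ with
\[
|\phi_i(y^{s_i}\xi_i)|\ge M^{-1}\|\phi_i\|\,\|\xi_i\|\qquad\text{for all }i .
\]
\end{lem}

\begin{proof}
We have $\|y^{\pm1}\|_E\le Q^{mn}\le M$. We may assume that $\phi_i$ and $\xi_i$
have norm $1$. The function $x\mapsto\phi_i(x^{s_i}\xi_i)$ lies in $R_n$,
because the minors of $x^{-1}$ are, up to sign, the complementary minors of $x$.
Its norm is $1$ by the definition of the cones. By Lemma \ref{lem:poly}(2) the
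product of the sixteen functions has norm at least $4^{-256n^2}$. So the product
has absolute value at least $4^{-256n^2}Q^{-B}$ at some $y\in Y$. Each factor
is at most $Q^{mn}$ there, so each is at least $M^{-1}$.
\end{proof}

\subsection{Step 2: a very contracting element}
Let
\[
\nu=\sup\{\|w^{-1}\eta\|:\eta\in\cX,\ \|\eta\|=1\}.
\]
The product of the Weyl conjugates of the weight of $e_I$ is trivial, so one of
them has absolute value at most $1$ at $a$. Hence $\nu\ge1$. Choose a unit
vector $\eta_0\in\cX$ with $\|w^{-1}\eta_0\|\ge\nu/2$. By Lemma \ref{lem:sep}
there is $y_0\in Y$ with
$|\phi(y_0^{\pm1}w^{-1}\eta_0)|\ge M^{-2}\nu$ for both signs. We can thus write
\[
\phi\circ y_0^{\pm1}w^{-1}=\mu_\pm\phi_\pm,\qquad
\phi_\pm\in\cX^*,\quad\|\phi_\pm\|=1,\quad|\mu_\pm|\ge M^{-2}\nu .
\]
Put $x=wy_0w^{-1}$ and $\lambda_\pm=\lambda\mu_\pm$. For $\eta\in\cX$ the vector
$y_0^{\pm1}w^{-1}\eta$ has norm at most $M\nu\|\eta\|$. Applying \eqref{eq:w} to
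it and dividing by $\mu_\pm$, we get
\begin{equation}\label{eq:x}
\|\lambda_\pm^{-1}x^{\pm1}\eta-\phi_\pm(\eta)\xi\|\le M^{-17}\|\eta\|
\quad(\eta\in\cX),\qquad|\lambda_\pm|\ge M^8 .
\end{equation}

\subsection{Step 3: the two players}
By Lemma \ref{lem:sep} there is $y_1\in Y$ with
$|\phi_\pm(y_1^{\pm1}\xi)|\ge M^{-1}$ for all four choices of signs. Apply the
lemma again to the forms $\phi_\pm\circ y_1^{\alpha}$ and the vectors
$y_1^{-\beta}\xi$, where $\alpha,\beta\in\{0,1\}$, with both signs $s$. This
makes sixteen conditions, and all these forms and vectors have norm at least
$M^{-1}$. We obtain $y_2\in Y$ such that every element $c$ of
\[
\mathcal C=\{y_1,y_1^{-1}\}\cup
\{y_1^{\alpha}y_2^{s}y_1^{-\beta}:\alpha,\beta\in\{0,1\},\ s=\pm1\}
\]
satisfies
\begin{equation}\label{eq:c}
\|c\|_E\le M^3,\qquad|\phi_+(c\xi)|\ge M^{-3},\qquad|\phi_-(c\xi)|\ge M^{-3}.
\end{equation}
The players are
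\[
g_1=xy_1,\qquad g_2=y_2g_1y_2^{-1}.
\]
Both lie in $\gS^{2j_0+4m}$.

\subsection{Step 4: ping-pong}
Each of $g_1^{\pm1},g_2^{\pm1}$ is written above with one occurrence of
$x^{\pm1}$. When two of these letters are adjacent and do not cancel, what
stands between the two occurrences is an element of $\mathcal C$. Hence a
nontrivial cyclically reduced word in $g_1,g_2$ is conjugate to a nonempty
product $g$ of factors $x^{\pm1}c$ with $c\in\mathcal C$. We must show that
$g\ne1$.

Let $\mathcal D=\{\eta\in\cX:\|\eta-\xi\|\le M^{-7}\}$. For $\eta\in\mathcal D$
and $c\in\mathcal C$, \eqref{eq:c} gives $\|c\eta\|\le M^4$ and
$|\phi_\pm(c\eta)|\ge M^{-3}-M^{-4}\ge M^{-4}$. By \eqref{eq:x},
\[
x^{\pm1}c\eta=\lambda_\pm\phi_\pm(c\eta)\,\eta',\qquad
\|\eta'-\xi\|\le M^{-17}M^4M^4=M^{-9}.
\]
So each factor sends a vector of $\mathcal D$ to a vector of $\mathcal D$ times
a scalar of absolute value at least $M^4$. It follows that
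$\|g\xi\|\ge M^4/2>\|\xi\|$. This proves Proposition \ref{prop:pingpong}.\qed

\section{The height gap in characteristic zero}\label{sec:gap}

It remains to secure (H) over number fields. We show that a set which is dense
in degree a large multiple of $n$ cannot have small height.

\begin{prop}\label{prop:gap}
Let $A=\lceil\exp(43)\rceil$ and $t=An$. If $\BK$ is a number field and
$\gS\subset\BG(\BK)$ is $t$-dense, then $h_{\SL}(\gS)\ge1$.
\end{prop}

\begin{proof}
We may assume $n\ge A^2$. Let $\mathcal A$ be the span of the operators
$g^{\otimes t}$, $g\in\BG$, and let $\rho=\dim\mathcal A$. This is also the
dimension of the space of functions on $\BG$ given by forms of degree $t$. Some
$\dim\BG\ge n^2/3$ matrix entries are algebraically independent on $\BG$, so
\begin{equation}\label{eq:rank}
\rho\ge(n^2/3t)^t .
\end{equation}
In characteristic zero $\mathcal A$ is a semisimple algebra, and the trace form
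of its action on the $t$-th tensor power is nondegenerate. Since $\gS$ is
$t$-dense, there are $y_1,\dots,y_\rho\in\gS$ whose tensor powers form a basis
of $\mathcal A$. Hence
\[
\Delta=\det\big(\tr(y_iy_j)^t\big)_{i,j}\ne0 .
\]
This number is unchanged when $\gS$ is conjugated by an element of
$\SL_n(k_v)$. Letting $\alpha$ run over the exponents of the monomials of degree
$t$ in $n^2$ variables, we have
\begin{equation}\label{eq:multi}
\tr(yz)^t=\sum_\alpha\frac{t!}{\alpha!}\;y^\alpha\,(z^{\mathsf T})^\alpha .
\end{equation}

\emph{Infinite places.} The vector
$\big((t!/\alpha!)^{1/2}y^\alpha\big)_\alpha$ has squared length
$(\sum_{i,j}|y_{ij}|^2)^t\le(n\|y\|^2)^t$, and the same holds for the transpose.
By the Cauchy--Binet formula and the inequalities of Cauchy--Schwarz and
Hadamard,
\begin{equation}\label{eq:arch}
|\Delta|_v\le\big(n\|\gS\|_v^2\big)^{t\rho}.
\end{equation}

\emph{Finite places.} Put $s=\lceil12t/\log n\rceil\le t/2$. Call $\alpha$
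\emph{exceptional} if its monomial involves at most $t-s$ distinct variables.
The number of exceptional $\alpha$ is at most
\[
\binom{n^2}{t-s}4^t\le(8e)^t(n^2/t)^{t-s}.
\]
By \eqref{eq:rank} this is at most $(24e)^t(n/A)^{-s}\rho\le e^{-t}\rho$,
because $(n/A)^s\ge n^{s/2}\ge e^{6t}$.

If $\alpha$ is not exceptional, its entries that exceed $1$ have sum at most
$2s$. So $\alpha!$ divides $(2s)!$, and $t!/\alpha!$ is divisible by the integer
$\mu=t!/(2s)!$. Expand $\Delta$ by \eqref{eq:multi} and the Cauchy--Binet
formula. Each term involves $\rho$ distinct exponents $\alpha$, of which at
least $(1-e^{-t})\rho$ are not exceptional. Therefore
\begin{equation}\label{eq:finite}
|\Delta|_v\le|\mu|_v^{(1-e^{-t})\rho}\,\|\gS\|_v^{2t\rho}.
\end{equation}

\emph{The product formula.} Take the infimum over conjugates in \eqref{eq:arch}
and \eqref{eq:finite}, and sum over all places. Since
$\sum_{v\nmid\infty}n_v\log|\mu|_v=-\log\mu$, we get
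\[
0\le t\log n+2t\,h_{\SL}(\gS)-(1-e^{-t})\log\mu .
\]
As $t\le n^{3/2}$, we have $2s\log t\le36t+3\log n\le39t$. Hence
\[
\log\mu\ge t\log t-t-2s\log t\ge t\log t-40t .
\]
Also $e^{-t}\log\mu\le t$. Thus $2h_{\SL}(\gS)\ge\log(t/n)-41\ge2$.
\end{proof}

\begin{cor}\label{cor:gap}
If $\gS\subset\BG(\Qb)$ and $\gS^m$ is $An$-dense, then $h_\BG(\gS^m)\ge1$ and
$\hh(\gS)\ge1/(mn^2)$.
\end{cor}

\begin{proof}
The first assertion follows from Proposition \ref{prop:gap} and
\eqref{eq:heights}. Lemma \ref{lem:sqrt} for $\SL_n$ gives
$h_{\SL}(\gS^{mn^2})\ge\sqrt n/2\ge1+\frac12\log n$. So $\hh(\gS^{mn^2})\ge1$
by \eqref{eq:heights}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

For groups of bounded rank we quote two theorems of Breuillard. For each $d$
there is $N(d)$ such that, over any field, if $\gS\subset\GL_d$ generates a
group which is not virtually solvable then $\gS^{N(d)}$ contains two independent
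elements \cite[Theorem 1.1]{Br1}. For each $d$ we have $\gep(d)>0$
\cite[Theorem 1.1]{Br2}.

\begin{proof}[Proof of Theorem \ref{thm2}]
By the first of these theorems we may assume $n>n_0$. If some trace is
transcendental, Lemma \ref{lem:field}(1) gives (H) over a function field, and
Proposition \ref{prop:pingpong} proves all the assertions.

Otherwise, by Lemma \ref{lem:field}(2), the characteristic is zero and we may
assume that $\gS\subset\BG(\BK)$ for a number field $\BK$. It suffices to find
$m$ of the stated size with $h_\BG(\gS^m)\ge1$, and then to apply Proposition
\ref{prop:pingpong} to $\gS^m$. In case (2) take $m=L$ and use
\eqref{eq:heights}. In cases (3) and (4) use Corollary \ref{cor:gap}. The set
$\gS^m$ is $An$-dense for $m=n^2(L+n^7)$ in case (3), by Proposition
\ref{prop:escape}. It is $An$-dense for $m=(n^2+1)^{An}$ in all cases, by Lemma
\ref{lem:trivial} and \eqref{eq:rho}.
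\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Apply Lemma \ref{lem:simple} over the algebraic closure $\gO$ of $K$. Elements
with independent images under $\pi$ are independent, and
$\gS_1\subset\gS^{12d}$. So it suffices to find an independent pair in a
suitable power of $\pi(\gS_1)$. If $\BH$ has rank at most $n_0$, apply
Breuillard's theorem in the adjoint representation, whose dimension is bounded.

Otherwise $\BH$ has classical type. There are then a classical group
$\BG\le\SL_n$ with $n_0<n\le2d$ and an isogeny $\BG\to\BH$. For type $B_r$ in
characteristic $2$ we use the exceptional isogeny from $\Sp_{2r}$. The map
$\BG(\gO)\to\BH(\gO)$ is onto and has finite central kernel. So the preimage
$\gS'$ of $\pi(\gS_1)$ is finite and symmetric and generates a Zariski dense
subgroup, and independent pairs in $\BG(\gO)$ have independent images. Now apply
parts (1) and (4) of Theorem \ref{thm2} to $\gS'$.
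\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We keep the notation of the last proof. The function $N_0$ is nondecreasing,
and $\gep$ is nonincreasing and hence bounded above.

For the bound on $N_0(d)$, the case of bounded rank is as before. In the other
case either Theorem \ref{thm2}(1) applies to $\gS'$, or by Lemma
\ref{lem:field} we may assume $\gS'\subset\BG(\Qb)$. Then
$\hh(\gS')\ge\gep(2d)$ and Theorem \ref{thm2}(2) applies. Thus
$N_0(d)\le d^C/\gep(2d)$.

For the lower bounds on $\gep(d)$, take $\gO=\Qb$. The last assertion of Lemma
\ref{lem:simple} gives
\[
\hh\big(\Ad\pi(\gS_1)\big)\le24d\,\hh(\gS).
\]
If $\BH$ has rank at most $n_0$, the left side is bounded below by an absolute
constant and we are done. Otherwise, inspection of the roots of the classical
groups shows that $\|a\|\le\max_\alpha|\alpha(a)|$ for $a\in T(k_v)$. By the
Cartan decomposition $\|g\|\le\|\Ad g\|$ for all $g\in\BG(k_v)$, where the Lie
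algebra is given any $U$-invariant norm. Hence
\[
\hh(\gS')\le\hh\big(\Ad\pi(\gS_1)\big)\le24d\,\hh(\gS).
\]
Corollary \ref{cor:gap} with $m=(n^2+1)^{An}$ now gives $\gep(d)\ge d^{-Cd}$.
Finally $(\gS')^{N_0(n)}$ contains an independent pair, so
$|(\gS')^L|\ge\exp(n^9)$ for $L=2n^9N_0(n)$. By Proposition \ref{prop:escape} we
may also use Corollary \ref{cor:gap} with some $m\le n^CN_0(n)$. This gives
$1/\gep(d)\le d^CN_0(2d)$.
\end{proof}

The only step with a superpolynomial cost is the use of Lemma \ref{lem:trivial}
in degree $An$. By Theorem \ref{thm2}(3), a failure of the polynomial bound in
characteristic zero would require Zariski dense subgroups of classical groups
whose balls have fewer than $\exp(n^9)$ elements up to a superpolynomial radius.
We are not able to exclude such groups.

\section{Some applications}\label{sec:appl}

\subsection{Growth and uniform non-amenability}
The uniform statements in \cite[Section 8]{BG2} and in the introduction of
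\cite{Br1} now come with a rate.

\begin{cor}\label{cor:appl}
Let $\gS\subset\GL_d(K)$ generate a group $\gC$ which is not virtually solvable.
Put $N=\lceil d^C\rceil$ if $\operatorname{char}K>0$, and
$N=\lceil d^{Cd}\rceil$ otherwise. Then $|\gS^j|\ge2^{\lfloor j/N\rfloor}$ for
all $j$. For every $f\in\ell^2(\gC)$ there is $\sigma\in\gS$ with
$\|\sigma f-f\|\ge c\|f\|/N$, where $c>0$ is absolute.
\end{cor}

\begin{proof}
Let $g_1,g_2\in\gS^N$ be independent. The first claim is immediate. As a
representation of $\langle g_1,g_2\rangle$, the space $\ell^2(\gC)$ is a
multiple of the regular representation of the free group. So $g_1$ or $g_2$
moves $f$ by at least $c\|f\|$, and the triangle inequality gives the second
claim.
\end{proof}

Let $\omega(\gC)$ be the infimum, over all finite generating sets, of the
exponential growth rate of $\gC$. Sauer and Schesler \cite[Theorem D]{SS} proved
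an upper bound for the groups generated by elementary matrices over a finitely
generated ring. It implies $\log\omega(\SL_d(\BF_p[t]))\le d^{-1/5}$ when $d$ is
a large power of $2$. Together with Corollary \ref{cor:appl} this gives, for
such $d$,
\[
d^{-C}\le\log\omega\big(\SL_d(\BF_p[t])\big)\le d^{-1/5}.
\]
So the decay they discovered is in this case exactly polynomial.

\subsection{A lower bound}

\begin{prop}\label{prop:lower}
Let $K$ be $\BQ$ or $\BF_p(t)$, and let $d\ge4$. There is $\gS\subset\GL_d(K)$,
generating a group which is not virtually solvable, such that $\gS^m$ contains
no independent pair when $16m<\lfloor d/4\rfloor$.
\end{prop}

\begin{proof}
Let $r=\lfloor d/2\rfloor$ and $j=\lfloor r/2\rfloor=\lfloor d/4\rfloor$. The
free group $F_2=\langle a,b\rangle$ embeds in $\GL_2(K)$, so the wreath product
$F_2\wr\BZ/r$ embeds in $\GL_d(K)$. Let $\gS$ consist of the identity, the
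shift, the element $a$ placed at site $0$, the element $b$ placed at site $j$,
and their inverses. This set generates the wreath product.

A word of length less than $j$ cannot deposit both a letter $a^{\pm1}$ and a
letter $b^{\pm1}$ at the same site. So it is trivial as soon as it is trivial in
the metabelian quotient $\BZ^2\wr\BZ/r$. If $16m<j$, every pair $x,y\in\gS^m$
therefore satisfies the relation $[[x,y],[x^{-1},y]]=1$, which is nontrivial and
has length at most $16$.
\end{proof}

\end{document}
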